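# Bowditch representations are stable, for all orientable surfaces and all free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlich proved that Bowditch representations and simple-stable representations into the isometry group of a Gromov-hyperbolic space coincide for the one-holed torus and the four-holed sphere. We prove this for every compact orientable surface of negative Euler characteristic and every geodesic hyperbolic space. We also weaken the hypothesis: it suffices that all simple closed curves be loxodromic and that only finitely many be shorter than a single threshold. By a second argument, we prove that in free groups of every rank, linear growth of translation lengths of primitive elements is equivalent to primitive stability.

## 1. Introduction

Let $X$ be a geodesic $\delta$-hyperbolic space, with $\delta>0$ and base point $o$. We assume neither properness nor visibility. Let $G$ be a finitely generated free group or a closed hyperbolic surface group. Fix a word metric $d_G$, and let $\|g\|$ be the least word length in the conjugacy class of $g$.

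Given any representation $\rho:G\to\mathrm{Isom}(X)$, write $gx$ for $\rho(g)x$ and set
$$\operatorname{disp}(g)=\inf_x d(x,gx),\qquad \ell(g)=\lim_k \tfrac1k\, d(o,g^ko).$$
Then $\ell\le \operatorname{disp}\le \ell+O(\delta)$ [CDP, Ch. 10, Prop. 6.4]. We call $g$ *loxodromic* if $\ell(g)>0$.

A set $\mathcal W\subset G\setminus\{1\}$ is *stable* if there is $\kappa$ such that
$$d_G(u,v)\le \kappa\, d(uo,vo)+\kappa$$
whenever $u,v$ lie on a Cayley graph geodesic joining the two fixed points at infinity of some $w\in\mathcal W$. It satisfies the *Bowditch condition* if there are $C,D>0$ with
$$\operatorname{disp}(w)\ge \|w\|/C-D\qquad\text{for all } w\in\mathcal W.$$
Stability implies the Bowditch condition: apply it to powers of $w$. The problem is the converse.

A *curve* is an isotopy class of essential, non-peripheral simple closed curves. The representation is *simple-stable* if the elements representing curves form a stable set. For a free group, it is *primitive-stable* [M] if the primitive elements form a stable set.

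### Previous results

- For $F_2$, equivalently the one-holed torus, and $X=\mathbb H^3$, Lee–Xu [LX] and Series [Se] proved that primitive stability is equivalent to the conditions of Bowditch [Bo] and Tan–Wong–Zhang [TWZ]. Fléchelles [F] treated $\mathbb H^d$ under additional assumptions.
- For geodesic hyperbolic visibility spaces, Schlich proved that the Bowditch condition implies stability for $F_2$ [S1] and for the four-holed sphere [S2]. Trace conditions for the latter in $\mathrm{SL}_2(\mathbb C)$ are due to Maloni–Palesi–Tan [MPT].
- For $F_2$, Schlich [S3] later showed that it suffices that all primitive elements be loxodromic and that finitely many primitive classes have $\ell\le329\delta$.
- The converse is also known when $\mathcal W$ consists of all nontrivial elements of the group [DGLM] or of a characteristic subgroup [R1]. For discrete faithful representations $F_n\to \mathrm{PSL}_2(\mathbb C)$, primitive stability is characterized in [JKO].

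I know of no earlier proof of the converse, for arbitrary representations, for any orientable surface of higher complexity or for $F_n$ with $n\ge3$. Simple-stable representations of closed surface groups need not be convex cocompact [R2, MW].

### New results

**Theorem A.** *Let $S$ be a compact connected orientable surface with $\chi(S)<0$, other than a pair of pants. There is a constant $K_S$, depending only on $S$, with the following property. Let $\rho:\pi_1S\to\mathrm{Isom}(X)$ be a representation. Let $\eta$ be the infimum of $\ell$ over curves, and let $B$ be the maximum of $\ell$ over boundary components ($B=0$ if $S$ is closed). The following are equivalent.*

1. *$\rho$ is simple-stable.*
2. *The curves satisfy the Bowditch condition.*
3. *Every curve is loxodromic, and for every $K$ only finitely many curves have $\ell\le K$.*
4. *$\eta>0$, and only finitely many curves have $\ell\le K_S\big(\delta+B+\delta\log^+(\delta/\eta)\big)$.*

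A pair of pants has no curves. The main theorem of [S2] is (1)⇔(2) for the four-holed sphere and visibility spaces.

**Theorem B.** *For $n\ge2$ and $\rho:F_n\to \mathrm{Isom}(X)$, the following are equivalent.*

1. *$\rho$ is primitive-stable.*
2. *The primitive elements satisfy the Bowditch condition.*
3. *The orbit map of each proper free factor is a quasi-isometric embedding, and for every $K$ only finitely many primitive conjugacy classes have $\ell\le K$.*

No uniformity over the free factors is assumed in (3).

For the one-holed torus, the threshold of [S3] is better than that of Theorem A(4), since it involves neither $B$ nor $\eta$. In general, however, the logarithmic term is necessary.

**Proposition C.** *For each $\eta\in(0,\frac12)$, the four-holed sphere group has a representation into $\mathrm{Isom}(\mathbb H^2)$ that is not simple-stable, although $B\le\eta$, one curve has $\ell=\eta$, and all other curves have $\ell\ge2\log(1/\eta)$.*

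### Methods

Theorem A rests on a coarse substitute for Thurston's pleated surfaces (Proposition 3.1). We obtain it by combining a subquadratic filling inequality with a separator estimate, which uses Baker's layering trick [Ba].

Theorem B uses minimal carrier graphs, in the spirit of White [W] and Kapovich–Weidmann [KW], and a version of Birkhoff's curve shortening.

In both proofs, new points are chosen deep inside geodesic segments. This keeps the errors caused by $\delta$ from accumulating.

## 2. Preliminaries

We use two standard facts [CDP, Ch. 3].

- *Morse lemma.* Quasi-geodesics with the same endpoints are at Hausdorff distance bounded in terms of their constants and $\delta$.
- *Local-to-global principle.* Given quasi-geodesic constants, there is $L$ such that a path satisfying them on all subintervals of length at most $L$ is a quasi-geodesic, with uniform constants.

We may replace $X$ by its metric ultrapower. This space is geodesic, contains $X$ equivariantly, and satisfies the same four-point inequality. So $\delta$ changes by at most a universal factor, while $\ell$ and stability are unchanged.

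If $g$ is loxodromic, the Morse lemma shows that the segments $[g^{-k}o,g^ko]$ ultraconverge to a geodesic line at finite Hausdorff distance from $\langle g\rangle o$. We call such a line, oriented in the direction of translation, an *axis* of $g$. It need not be $g$-invariant.

We rescale so that triangles are $1$-thin, meaning that points with the same image in the comparison tripod are at distance at most $1$. Geodesics have unit speed, and $0<\eta\le1$ in this section.

**Lemma 2.1.** *Let $\gamma:[0,T]\to X$ and $c:[s,t]\to X$ be geodesics whose corresponding endpoints are within $R$. There is $\tau$ with $|\tau-s|\le R$ and $|\tau+T-t|\le R$ such that $d(\gamma(u),c(\tau+u))\le2$ for $R\le u\le T-R$.*

*Proof.* Let $\sigma$ be a geodesic from $\gamma(0)$ to $c(t)$, of length $L$, and put $\tau=t-L$. The bounds on $\tau$ follow from the triangle inequality. Thinness of the two triangles adjacent to $\sigma$ gives $d(\gamma(u),\sigma(u))\le1$ for $u\le T-R$, and $d(\sigma(u),c(\tau+u))\le1$ for $R\le u\le L$. ∎

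**Lemma 2.2.** *Let $g$ have axis $c$ and $\ell=\ell(g)\ge\eta$. Then:*

(a) *$d(g^jc(t),c(t+j\ell))\le8$ for all $j\in\mathbb Z$ and $t\in\mathbb R$;*

(b) *$d(x,c)\le d(x,gx)+\log_2(1/\eta)+20$ for all $x\in X$.*

*Proof.* (a) Apply Lemma 2.1 to longer and longer segments of $g^jc$ and $c$. In the limit we get $\tau_j$ with $d(g^jc(t),c(t+\tau_j))\le2$ for all $t$. Thus $|\tau_{i+j}-\tau_i-\tau_j|\le6$. Since $\tau_j/j\to\ell$, it follows that $|\tau_j-j\ell|\le6$.

(b) Let $c(t)$ be a nearest point to $x$, at distance $r$, and let $N=\lceil100/\eta\rceil$. By (a), $d(g^jx,c)\ge r-8$ for all $j$.

Consider the quadrilateral with vertices $c(t),x,g^Nx,c(t+N\ell)$. A point of $[c(t),x]$ or $[c(t+N\ell),g^Nx]$ that is within $2$ of $c$ is within $18$ of that side's endpoint on $c$. Hence $c(t+N\ell/2)$ is within $2$ of $[x,g^Nx]$. By repeated bisection, it is within $2+\lceil\log_2N\rceil$ of some $[g^jx,g^{j+1}x]$. Therefore $r-8\le d(x,gx)+2+\lceil\log_2N\rceil$. ∎

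A sequence $(x_i)_{i\in\mathbb Z}$ is *$\eta$-guided* by a geodesic line $c$ if there are times $t_i$ with
$$t_{i+1}\ge t_i+\eta,\qquad d(x_i,c(t_i))\le10 .$$
This property passes to bi-infinite subsequences. In Lemma 2.2, the $\langle g\rangle$-orbit of any point of $c$ is $\eta$-guided by $c$. The next lemma inserts new terms with no loss in the constants.

**Lemma 2.3.** *Let $(x_i)$ be $\eta$-guided by $c$. Let $\gamma:[0,T]\to X$ be a geodesic whose endpoints are within $D$ of $x_i$ and $x_{i+1}$ respectively. Let $u_1<\dots<u_N$ lie in $[D+11,T-D-11]$, with gaps at least $\eta$, and let $d(y_j,\gamma(u_j))\le8$. After inserting $y_1,\dots,y_N$ between $x_i$ and $x_{i+1}$, the sequence is still $\eta$-guided by $c$, with the old times unchanged.*

*Proof.* Apply Lemma 2.1 to $\gamma$ and $c|_{[t_i,t_{i+1}]}$ with $R=D+10$. Give $y_j$ the time $\tau+u_j\in[t_i+1,t_{i+1}-1]$. ∎

A *$\kappa$-embedding* is a $1$-Lipschitz map $f:Y\to X$ such that $d_Y(p,q)\le\kappa\, d(fp,fq)+\kappa$ for all $p,q$.

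**Lemma 2.4.** *If consecutive terms of an $\eta$-guided sequence are joined by $\kappa$-embedded intervals, the concatenation is a $\kappa'$-embedding, where $\kappa'$ depends only on $\kappa$ and $\eta$.*

*Proof.* Call the concatenation $f$. By the Morse lemma there is $M=M(\kappa)$ such that each $p$ in the $i$-th interval has a time $t(p)\in[t_i,t_{i+1}]$ with $d(fp,c(t(p)))\le M$. At the junctions we use the times $t_i$.

Let $p<q$ lie in different intervals. The junctions cut $[p,q]$ into at most $2+(t(q)-t(p))/\eta$ pieces. A piece $[p',q']$ has length at most $\kappa(t(q')-t(p')+2M+1)$. Sum these bounds and use $t(q)-t(p)\le d(fp,fq)+2M$. ∎

A set is stable as soon as every sequence in it has a stable subsequence. The following criterion allows the base point to vary.

**Lemma 2.5.** *Suppose $G$ contains a loxodromic element, and let $w_m\in G\setminus\{1\}$. Suppose there is $\kappa$ such that, for each $m$, there are a point $x_m\in X$ and a sequence $(g_i)_{i\in \mathbb Z}$ in $G$ satisfying:*

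- *each generator of $G$ moves $x_m$ by at most $\kappa$;*
- *$(g_i)$ is at finite Hausdorff distance from $\langle w_m\rangle$, and $d_G(g_i,g_{i+1})\le\kappa$;*
- *$|i-j|\le\kappa\, d(g_ix_m,g_jx_m)+\kappa$ for all $i,j$.*

*Then $(w_m)$ has a stable subsequence.*

*Proof.* It suffices to show that the sequences $(g_io)$ are uniform quasi-geodesics along a subsequence. Indeed, the orbit map is Lipschitz, so the $(g_i)$ are then uniform quasi-geodesics in $G$, and the Morse lemma in $G$ gives stability.

Let $c$ be an axis of a fixed loxodromic element. By Lemma 2.2(b), after increasing $\kappa$ we may assume that $x_m=c(u_m)$ and $o=c(0)$. If $(u_m)$ has a bounded subsequence, we are done. Otherwise, reversing $c$ if necessary, assume $u_m\to+\infty$.

Fix $g\in G$. The distances $d(x_{m'},gx_{m'})$ are bounded in $m'$. Apply Lemma 2.1 to $c|_{[0,u_{m'}]}$ and its translate by $g$, with $m'\gg m$. For large $m$, this puts $gx_m$ within $2$ of some $c(v)$ with $v\ge0$. Comparing distances from $o$ gives $|v-u_m|\le d(o,go)+2$. Hence
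$$d(x_m,gx_m)\le d(o,go)+4\quad\text{for all large } m.$$

Given $L$, apply this to the finitely many $g$ of word length at most $\kappa L$. For large $m$, the sequence $(g_io)$ is then an $L$-local quasi-geodesic with constants independent of $L$. The local-to-global principle finishes the proof. ∎

## 3. Surfaces

In this section, implicit constants depend only on $S$. Until §3.4, assume that every curve has $\ell\ge\eta$, where $0<\eta\le1$, and that every boundary component has $\ell\le B$. Put
$$\Lambda=1+B+\log(1/\eta).$$

Graphs are finite and piecewise linearly embedded in the interior of $S$. The *regions* of a graph $\Gamma$ are the pieces obtained by cutting $S$ along $\Gamma$. A *collar* is an annular region containing a component of $\partial S$. We say that $\Gamma$ *fills* if all its regions are discs or collars. A filling graph is connected.

Fix a curve $w$. We also write $w$ for the element of $\pi_1S$ generating the stabilizer of a chosen lift $\tilde w$, and we let $c$ be an axis of this element in $X$.

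**Definition.** A *net* for $w$ consists of:

- a graph $\Gamma$, with full preimage $\tilde\Gamma$ in the universal cover;
- an embedded representative of $w$, transverse to $\Gamma$ and missing its vertices;
- a continuous equivariant map $f:\tilde\Gamma\to X$ sending each edge to a piecewise geodesic path, possibly constant.

We call $f(p)$ the *label* of $p$. We require that the labels of the successive crossings of $\tilde w$ with $\tilde\Gamma$, if there are any, be $\eta$-guided by $c$.

All lengths on a net are lengths of images under $f$. A subgraph of a net is a net.

**Proposition 3.1.** *Every curve has a filling net of length $O(\Lambda)$.*

Filling nets exist. Take two parallel copies of $w$, one on each side, join them by an arc crossing $w$ once, and extend to a filling graph with no further crossing. Choose any $f$ that sends a crossing on $\tilde w$ to $c(0)$. By Lemma 2.2(a), this is a net. We will show that long nets can be shortened.

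We need one elementary construction. Let $H$ be a filling graph with a rooted spanning tree. While some edge outside the tree separates a disc region from a different region, delete that edge. The complement of the tree in $S$ is connected, so at the end there is at most one disc region. By Euler's formula, $O(1)$ edges remain outside the tree.

These edges, together with the tree paths from their endpoints to the root, form a filling subgraph. We call it a *spine* of $H$. After bivalent vertices are erased, a spine has $O(1)$ edges.

### 3.1. A subquadratic filling

The *perimeter* $\operatorname{per}(U)$ of a region is the length of its boundary on the graph, counted with multiplicity. For a filling graph $H$, put
$$\operatorname{area}(H)=\sum_U\operatorname{per}(U)^2 .$$

**Lemma 3.2.** *If $w$ has a filling net of length at most $P$, where $P\ge1$, then it has a filling net of area $O(P^{3/2}+(1+B)^2)$.*

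*Proof.* Pass to a spine $\Gamma$ and put $r=\sqrt P$. Subdivide $\Gamma$, away from $w$, into $O(r)$ edges of length at most $r$. The boundaries of the regions are then divided into $O(r)$ *sides*.

The curve $w$ meets $\Gamma$, which cuts it into arcs that we call *strands*. Each strand is parallel to an embedded arc in the boundary of its region. So the end labels of a lifted strand are within $2P$ of each other.

**Bands.** If a strand bounds a disc together with a subarc of a single side, take an innermost such disc and isotope $w$ across it. This deletes two crossings, so we still have a net. We may therefore assume that there are no such strands.

Call two strands parallel if they bound a rectangle together with two subarcs of sides. By Euler's formula there are $O(r)$ parallelism classes. Enclose the classes in pairwise disjoint rectangles, called *bands*. A band has two ends, each contained in a side, and two *rails* disjoint from $w$.

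Lift a band. Let $\gamma:[0,T]\to X$ be a geodesic joining the end labels of one rail, so that $T\le2P$. Add both rails to the graph. For each integer $u\in[r+11,T-r-11]$, in order, add a *rung* that joins the two rails and crosses each strand of the band once. Map this entire rung to the point $\gamma(u)$. Map the rails geodesically between successive vertices, and extend equivariantly.

Every strand in the lifted band has end labels within $r$ of the endpoints of $\gamma$. Apply Lemma 2.3 to each strand of $\tilde w$, using the corresponding translate of $\gamma$, reversed if necessary. It shows that the enlarged graph is a net.

Each band is now cut into $O(P)$ discs of perimeter $2$ and at most two discs of perimeter $O(r)$. So the bands contribute $O(rP)$ to the area. Each rail has length $O(P)$. The remaining $O(r)$ regions are discs or collars, are disjoint from $w$, and have total perimeter $O(rP)$.

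**The remaining regions.** Choose universal constants $L,\lambda$ such that $L$-local $(1,1)$-quasi-geodesics are $(\lambda,\lambda)$-quasi-geodesics.

Suppose a remaining region has perimeter greater than $L$, and has a boundary arc of length $s\le L$ whose lift has end labels at distance at most $s-1$. Cut this arc off by a new edge, mapped to a geodesic. This creates a disc of perimeter at most $2L$ and lowers the perimeter of what is left by at least $1$. Repeat as long as possible. There are $O(rP)$ steps in total.

Suppose a region has perimeter $p>L$ at the end. Its lifted boundary, traversed indefinitely, is an $L$-local $(1,1)$-quasi-geodesic. Hence $p\le\lambda\ell(g)$, where $g$ is the element represented by that boundary. So the region is a collar and $p\le\lambda B$. There are $O(1)$ collars, and the area bound follows. ∎

### 3.2. A separator estimate

**Lemma 3.3.** *Let $H$ be a filling graph with nonnegative edge lengths and $\operatorname{area}(H)\le k^2$, where $k>0$. Then $H$ has a subgraph of length $O(k)$ whose regions are discs, collars, and $O(1)$ annuli whose cores are curves.*

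*Proof.* Call the regions of $H$ *faces*. Call a connected subset of $S$ *cyclic* if its fundamental group has cyclic, possibly trivial, image in $\pi_1S$.

Let $h:H\to\mathbb R$ be the distance from a root vertex. For a face $U$, with boundary $\partial U\subset H$, the set $h(\partial U)$ is an interval of length at most $\operatorname{per}(U)$.

For $t\in[0,k)$, mark the faces for which this interval meets $t+k\mathbb Z$. Let $Z_t$ be the union of the boundaries of the marked faces. Then
$$\int_0^k\operatorname{length}(Z_t)\,dt\le\sum_U \operatorname{per}(U)^2\le k^2.$$
Fix $t$ such that $Z=Z_t$ has length at most $k$.

At most $|\chi(S)|$ regions of $Z$ are non-cyclic. Indeed, filling in their complementary discs gives disjoint incompressible subsurfaces of negative Euler characteristic.

Let $V$ be a non-cyclic region of $Z$. It contains no marked face, because a marked face is itself a cyclic region of $Z$. Since $V$ is connected, $h(V\cap H)$ lies in a single component of $\mathbb R\setminus(t+k\mathbb Z)$.

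Let $Y$ be a spine of $H$ built from a shortest-path tree. It consists of $O(1)$ shortest paths from the root and $O(1)$ further edges, each of length at most $k$. Hence $Y\cap V$ has length $O(k)$.

For each non-cyclic $V$, add to $Z$ the edges of $Y$ lying in $V$. The resulting graph has length $O(k)$. Each of its regions either is a cyclic region of $Z$ or misses $Y$. Thus all its regions are cyclic.

We now remove superfluous components. If a component lies in a disc, choose the disc with boundary disjoint from the graph, and delete everything inside it. All regions remain cyclic. When no such component is left, each region is a disc or is incompressible, and so is a disc or an essential annulus.

If a remaining component is cyclic, its regular neighbourhood together with the adjacent disc regions is an annulus. This annulus lies between two annular regions, which are distinct because $\chi(S)<0$. Deleting the component merges them into one annulus.

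At the end no component lies in an annulus. So the annular regions other than collars have non-peripheral, pairwise non-isotopic cores, and there are $O(1)$ of them. ∎

### 3.3. Crossing the annuli

**Lemma 3.4.** *A net of length at most $Q$, whose regions are as in the conclusion of Lemma 3.3, extends to a filling net of length $O(Q+\Lambda)$.*

*Proof.* It suffices to add one arc of length $O(Q+\Lambda)$ across each annular region $A$ that is not a collar.

Lift $A$ to a strip with stabilizer $\langle g\rangle$. Let $a$ be an axis of $g$, and put $\ell=\ell(g)$. Every label on the boundary of the strip is moved at most $2Q$ by $g$. Thus $\eta\le\ell\le2Q$. By Lemma 2.2(b), all these labels lie within some $D=O(Q+\Lambda)$ of $a$.

**Case 1: no strand joins the two boundary circles of $A$.** Each strand in $A$ cuts off a disc. Removing these discs leaves an annulus which either misses $w$ or has $w$ as its core. In the second situation, take the strip containing $\tilde w$, and take $g=w$ and $a=c$.

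Choose points $p_0,p_1$ on the two boundary lines of the strip, outside the lifted discs. Let $x,y$ be their labels, and let $z\in a$ be within $D$ of $x$. By Lemma 2.2(a), there is $j$ with $d(z,g^jy)\le D+\ell+8$.

Add an embedded arc that lifts to an arc from $p_0$ to $g^jp_1$, and map it to $[x,z]\cup[z,g^jy]$. If $w$ is not the core, choose the arc disjoint from $w$. If $w$ is the core, let the arc cross it once, at a point labelled $z$. The crossing labels on $\tilde w$ are then the points $w^iz$, which are $\eta$-guided by $c$.

**Case 2: some strand joins the two boundary circles.** Choose an arc $\sigma$ parallel to such a strand and disjoint from $w$. Let $x,y$ be the end labels of a lift $\tilde\sigma$. Choose points $a(s)$ and $a(t)$ within $D$ of $x$ and $y$ respectively. Replacing $g$ by $g^{-1}$ and reversing $a$ if necessary, assume $s\le t$.

Put $E=D+2Q+11$. If $t-s\le2E$, add $\sigma$ and map $\tilde\sigma$ to $[x,y]$.

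Otherwise we use a spiral. Identify the strip with $\mathbb R\times[0,1]$ so that:

- $g$ is translation by $(1,0)$, and $\tilde\sigma=\{0\}\times[0,1]$, with label $x$ at $(0,0)$;
- the strands that cross the strip are vertical;
- all other strands miss $\mathbb R\times[\frac13,\frac23]$.

Put $z=a(s+E)$ and $N=\lfloor(t-s-2E)/\ell\rfloor$. Add the projection of the polygonal arc
$$(0,0)\to(0,\tfrac13)\to(-N,\tfrac23)\to(-N,1).$$
It is embedded in $A$ because its height is strictly increasing. Map its three pieces to $[x,z]$, to the point $z$, and to $[z,g^{-N}y]$. By Lemma 2.2(a), its length is
$$d(x,z)+d(g^Nz,y)\le 2D+2E+\ell+8=O(Q+\Lambda).$$

Up to translation, a strand crossing the strip is $\{\theta\}\times[0,1]$ with $0<\theta<1$. Its end labels are within $D+2Q$ of $a(s)$ and $a(t)$. Its new crossings have labels $gz,g^2z,\dots,g^Nz$, in this order. The point $g^jz$ is within $8$ of $a(s+E+j\ell)$, and $E\le E+j\ell\le t-s-E$. Lemma 2.3, applied with the geodesic $a|_{[s,t]}$, shows that we still have a net. ∎

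*Proof of Proposition 3.1.* Let $P_*$ be the infimum of the lengths of filling nets for $w$. Apply Lemmas 3.2, 3.3 and 3.4 in turn, starting with $P=P_*+1$. We get
$$P_*=O\big((P_*+1)^{3/4}+\Lambda\big).$$
Since $\Lambda\ge1$, this gives $P_*+1=O(\Lambda)$. ∎

### 3.4. Proof of Theorem A

The implication (1)⇒(2) was noted in the introduction, and (3)⇒(4) is immediate.

**(2)⇒(3).** Finiteness follows from $\operatorname{disp}\le\ell+O(\delta)$. Given a curve $\alpha$, choose a curve $\beta$ with $q=i(\alpha,\beta)>0$.

The Dehn twists $\beta_k=T_\alpha^k\beta$ satisfy $i(\beta_k,\beta)=kq^2$ [FM, Prop. 3.2]. So $\|\beta_k\|$ grows at least linearly in $k$. On the other hand, $\beta_k$ is represented by a word $\alpha^{\pm k}u_1\cdots\alpha^{\pm k}u_q$ with the $u_j$ independent of $k$. So $\operatorname{disp}(\beta_k)\le q\,d(o,\alpha^ko)+\text{const}$. The Bowditch condition now gives $\ell(\alpha)>0$.

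**(4)⇒(1).** Normalize $X$ as in §2 and replace $\eta$ by $\min(\eta,1)$. By Proposition 3.1, every curve has a net of length $O(\Lambda)$ whose graph is a spine. We claim that these spines lie in finitely many isotopy classes.

Up to homeomorphisms of $S$ there are finitely many spines. For each model $\Gamma_0$, fix a finite system of curves $\alpha_1,\dots,\alpha_p$ filling $S$, and represent them by closed edge paths in $\Gamma_0$. If $\phi(\Gamma_0)$ is the graph of one of our nets, then $\ell(\phi\alpha_j)=O(\Lambda)$ for all $j$.

Choose $K_S$ so that the threshold in (4) exceeds this bound. Then there are finitely many possible tuples $(\phi\alpha_j)_j$. A filling system has finite stabilizer in the mapping class group, where isotopies may move the boundary (the Alexander method [FM, §2.3]). So there are finitely many possible $\phi$ up to isotopy, which proves the claim.

Now let $(w_m)$ be a sequence of curves. After passing to a subsequence and applying ambient isotopies, their nets have the same graph $\Gamma$, with maps $f_m$. Fix a vertex $v\in\tilde\Gamma$ and put $x_m=f_m(v)$. The nets have bounded length, so the generators move $x_m$ by bounded amounts.

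Let $p_i$ be the successive crossings on $\tilde w_m$. Choose $g_i$ with $g_iv$ a bounded number of edges from $p_i$. Consecutive crossings are a bounded number of edges apart, because each strand is parallel to an embedded boundary arc of its region. Thus $d_G(g_i,g_{i+1})$ and $d(g_ix_m,f_m(p_i))$ are bounded independently of $m$ and $i$.

Finally, the definition of a net gives
$$d(f_m(p_i),f_m(p_j))\ge\eta|i-j|-20.$$
By Lemma 2.5, $(w_m)$ has a stable subsequence. Hence $\rho$ is simple-stable. ∎

## 4. Free groups

In Theorem B, (1)⇒(2) was noted in the introduction.

Assume (2). The finiteness in (3) follows as before. Let $A$ be a proper free factor. Extend a basis of $A$ to a basis of $F_n$, and let $b$ be one of the added elements. For $a\in A$, the word $ab$ is primitive and is cyclically reduced in this basis. Therefore $d(o,ao)\ge\operatorname{disp}(ab)-d(o,bo)$ grows at least linearly in the word length of $a$. This proves (3).

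For the rest of the section we assume (3) and prove (1). Primitive elements generate proper free factors, so they are loxodromic. By finiteness, they all have $\ell\ge\eta$ for some $\eta\in(0,1]$. We may assume that the orbit map of $F_n$ is **not** a quasi-isometric embedding, since otherwise (1) is trivial.

### 4.1. Two lemmas

**Lemma 4.1.** *Fix $V$. Consider the tuples $(a_1,\dots,a_r)$ that extend to a basis of $F_n$ and whose members all move some point $x$ by at most $V$. They lie in finitely many conjugacy classes of tuples. Moreover, there is $\kappa=\kappa(V,\rho)$ such that, if $r<n$, every nontrivial $a\in\langle a_1,\dots,a_r\rangle$ satisfies*
$$\ell(a)\ge1/\kappa,\qquad |a|\le\kappa\, d(x,ax)+\kappa,$$
*where $|a|$ is word length in the $a_i$.*

*Proof.* The elements $a_i$ and $a_ia_j$, for $i\ne j$, are primitive with $\ell\le2V$. So they have bounded translation length on the Cayley tree of a fixed basis.

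If the axes of $a_i$ and $a_j$ in that tree are at distance $e>0$, then $\|a_ia_j\|=\|a_i\|+\|a_j\|+2e$. Thus bounded neighbourhoods of these axes meet pairwise. By Helly's property they have a common vertex. Conjugating this vertex to $1$ bounds the word lengths of all the $a_i$, which proves finiteness.

If $r<n$, finiteness and (3) give a uniform $\epsilon>0$ with $\ell(a)\ge\epsilon|a|$ for all cyclically reduced words $a$ in the $a_i$. In particular, $\ell\ge\epsilon$ on all nontrivial elements. If a reduced word $a$ is not cyclically reduced, then $aa_j$ is cyclically reduced for some $j$. In either case $d(x,ax)\ge\epsilon|a|-V$. ∎

**Lemma 4.2.** *Let a subgroup $A\le F_n$, possibly trivial, act freely and isometrically on a metric tree $Y$. Suppose that $\ell(a)\ge1/\kappa$ for all $a\in A\setminus\{1\}$, and let $f:Y\to X$ be an equivariant $\kappa$-embedding.*

*Form a tree $Y'$ by attaching a segment $h$ of length $\lambda$ at a point $y\in Y$, and a copy $ah$ at each point $ay$. Extend $f$ to an equivariant $1$-Lipschitz map on $Y'$. If the image of the free end of $h$ is at distance at least $\lambda-\kappa$ from $f(Y)$, then $f$ is a $\kappa'$-embedding of $Y'$, where $\kappa'$ depends only on $\kappa$.*

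*Proof.* For $z\in Y'$, put $t(z)=d_{Y'}(z,Y)$. The hypothesis gives
$$t(z)-\kappa\le d(fz,f(Y))\le t(z).$$
Let $z,z'\in Y'$ and $D=d(fz,fz')$. Then $|t(z)-t(z')|\le D+\kappa$. This settles the case where $z$ and $z'$ lie on the same attached segment.

In general,
$$d_{Y'}(z,z')\le t(z)+t(z')+\kappa\big(t(z)+t(z')+D\big)+\kappa.$$
So it suffices to bound $t(z)$ linearly in $D$. This is immediate if $z$ or $z'$ lies in $Y$. Otherwise we may assume $z\in h$ and $z'\in ah$ with $a\ne1$. Then $d(fz,afz)\le2D+\kappa$.

By the Morse lemma, $f(Y)$ is $M$-quasiconvex for some $M=M(\kappa)$. Fix an integer $N>2\kappa(M+\kappa+4)$, and let $p$ be the midpoint of $[fy,a^Nfy]$. Then $p$ is within $M$ of $f(Y)$, and is more than $M+\kappa+4$ from both endpoints.

Every $q\in[fy,fz]$ satisfies $d(q,f(Y))\ge d(q,fy)-\kappa$. So $p$ is not within $2$ of $[fy,fz]$, nor of its translate by $a^N$. By thinness of quadrilaterals, $p$ is within $2$ of $[fz,a^Nfz]$. Hence
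$$t(z)-\kappa\le d(fz,f(Y))\le N(2D+\kappa)+2+M.\qquad∎$$

### 4.2. Carriers

A *carrier* is a finite connected metric graph $\Gamma$, with deck group identified with $F_n$, together with an equivariant $1$-Lipschitz map $f$ from its universal cover $\tilde\Gamma$ to $X$. In this section, lengths are measured in the graph. The *volume* of $\Gamma$ is its total length. A carrier is *$\kappa$-good for $w$* if $f$ is a $\kappa$-embedding on the axis of $w$ in $\tilde\Gamma$.

Every primitive $w$ has a $\kappa$-good carrier with $n$ edges, where $\kappa$ depends only on $\eta$. To see this, take a rose with one petal representing $w$. Map a lift of this petal isometrically to $[z,wz]$, where $z$ lies on an axis of $w$ in $X$. Then apply Lemmas 2.2(a) and 2.4.

Fix a sequence $(w_m)$ of primitive elements. We must find a stable subsequence. From now on, "bounded", "uniform" and $O(1)$ mean independent of $m$.

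A *good sequence* is a sequence of carriers $\Gamma_m$, indexed by infinitely many $m$, such that:

- the $\Gamma_m$ are uniformly good for the $w_m$;
- they have the same underlying combinatorial graph;
- each edge is either *short*, meaning of bounded length, or *long*, meaning of length tending to infinity.

Any sequence of uniformly good carriers with boundedly many edges has a subsequence of this kind. In particular, good sequences exist.

The *short subgraph* consists of all vertices and all short edges. Let $\Delta_m$ be the union of its non-contractible components. Define the complexity
$$\xi=\sum_{Y\text{ a component of }\Delta_m}(2\operatorname{rank}Y-1).$$
We have $\xi\le2n-1$, with equality exactly when $\Delta_m$ is connected of rank $n$. For subgraphs with no contractible components, this sum is monotone under inclusion, and it increases strictly unless the inclusion is a homotopy equivalence.

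Choose a good sequence $(\Gamma_m)$ with maximal $\xi$.

**Proposition 4.3.** *For this sequence, $\xi=2n-1$.*

*Proof.* Suppose not. Then each component of $\Delta_m$ has bounded volume and carries a proper free factor. By Lemma 4.1, its lifts are uniformly embedded in $X$, and $\ell$ is uniformly bounded below on the nontrivial elements of their stabilizers.

Start with such a lift, or with a single point and the trivial group. Apply Lemma 4.2 at most $6n$ times, each time attaching a segment whose length exceeds by at most $1$ the distance from the image of its free end to the previous image. Any resulting tree is $\kappa_0$-embedded, for a uniform $\kappa_0$.

Let $\kappa_1$ be the constant that Lemma 2.4 gives for $\kappa_0$ and $\eta$. Increase it so that $\kappa_1\ge\kappa_0$ and all $\Gamma_m$ are $\kappa_1$-good. These two constants are now fixed.

**Step 1: minimize.** Let $\mathcal C_m$ be the class of carriers that are $\kappa_1$-good for $w_m$ and contain $\Delta_m$. Containment means that the full preimage of $\Delta_m$ embeds equivariantly, with the same lengths and the same map to $X$. This class contains $\Gamma_m$.

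Choose $(\Gamma'_m,f)\in\mathcal C_m$ with volume within $1$ of the infimum. Prune leaves outside $\Delta_m$, and erase bivalent vertices other than the original vertices of $\Delta_m$. By Euler's formula, at most $3n$ edges lie outside $\Delta_m$. So, after passing to a subsequence, $(\Gamma'_m)$ is a good sequence.

Its short subgraph contains $\Delta_m$. By maximality of $\xi$, each component $Y$ of this short subgraph deformation retracts to a subgraph $Y_0$ that is either a vertex or a component of $\Delta_m$. Since $\xi<2n-1$, there is a long edge.

The lifts of long edges are uniformly embedded. For an edge crossed by the axis of $w_m$, this follows from goodness. Any other long edge can be remapped to a geodesic, and given length one more than that geodesic, without leaving $\mathcal C_m$. So its length exceeds the distance between the images of its lifted endpoints by at most $2$.

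For each lifted long edge $e$, choose equivariantly a geodesic joining the images of its endpoints. By the Morse lemma, this geodesic contains a point $p_e$ within $O(1)$ of the image of the midpoint of $e$. We choose the $p_e$ equivariantly too.

Let $c_m$ be an axis of $w_m$ in $X$. If $e$ lies on the axis of $w_m$ in the tree, the images of its endpoints are within $O(1)$ of $c_m$. Their distances from $p_e$ tend to infinity. By Lemma 2.1,
$$d(p_e,c_m)\le2\quad\text{for large }m.$$
Successive midpoints are farther and farther apart along a uniform quasi-geodesic, so their projections to $c_m$ occur in order and far apart. Thus, for large $m$, the points $p_e$ along the axis, if there are any, are $\eta$-guided by $c_m$.

**Step 2: rebuild.** Cut $\Gamma'_m$ at the midpoints of its long edges. Each piece, called a *star*, is a component $Y$ of the short subgraph with $k\le6n$ half-edges attached.

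Fix a lift of a star, with stabilizer $A$. Let $h_1,\dots,h_k$ represent the $A$-orbits of its half-edges, and let $p_1,\dots,p_k$ be the corresponding points $p_e$.

Let $Z_0$ be the lift of $Y_0$ in this lifted star. Inductively, put
$$\lambda_i=d(p_i,f(Z_{i-1}))+1.$$
Form $Z_i$ by attaching an $A$-orbit of segments of length $\lambda_i$ to $Z_{i-1}$. Attach the representative segment at a point whose image is within $\lambda_i$ of $p_i$, and map it at constant speed to a geodesic ending at $p_i$. By the choice of $\kappa_0$, every $Z_i$ is $\kappa_0$-embedded. Moreover,
$$\lambda_i\le|h_i|+O(1).\tag{4.1}$$

Replace each lifted star, equivariantly, by its tree $Z_k$. Glue the ends of the new segments in the pattern in which the half-edges were glued. The maps agree at the glued points, where they take the values $p_e$. The result is a tree with a free cocompact $F_n$-action, and so defines a carrier containing $\Delta_m$.

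If the old axis of $w_m$ crossed no long edge, it lies in a lift of $\Delta_m$ and is unchanged. Otherwise, the new axis is a concatenation of $\kappa_0$-embedded intervals joining the successive points $p_e$. By Lemma 2.4, the new carrier is $\kappa_1$-good for large $m$. In both cases it belongs to $\mathcal C_m$.

Comparing volumes gives $\sum\lambda_i\ge\sum|h_i|-1$, where the sums run over all half-edges of all stars. There are at most $6n$ terms. Together with (4.1), this gives
$$\lambda_i\ge|h_i|-O(1)\quad\text{for every half-edge.}\tag{4.2}$$

**Step 3: the original stars are uniformly embedded.** In a lifted star, let $W_i$ be the union of the lift of $Y$ and the $A$-orbits of $h_1,\dots,h_i$. By Lemma 4.1, $W_0$ is uniformly embedded. Its image lies within $O(1)$ of $f(Z_0)$.

Each $f(h_i)$ is a uniform quasi-geodesic whose endpoints are within $O(1)$ of the uniformly quasiconvex set $f(Z_i)$. Hence $f(W_i)$ lies within $O(1)$ of $f(Z_i)$ for all $i$.

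By (4.2), the image of the free end of $h_i$ is therefore at distance at least $|h_i|-O(1)$ from $f(W_{i-1})$. Applying Lemma 4.2 successively shows that the whole lifted star $W_k$ is uniformly embedded.

Every segment of $\tilde\Gamma'_m$ that is shorter than all the half-edges lies in a lifted star or in a long edge. So it is uniformly embedded. The lengths of the half-edges tend to infinity. By the local-to-global principle, $f:\tilde\Gamma'_m\to X$ is a quasi-isometric embedding for large $m$. Then the orbit map of $F_n$ is one too, contrary to our assumption. ∎

### 4.3. End of the proof of Theorem B

By Proposition 4.3, $\Delta_m$ is itself a carrier. It has bounded volume and fixed combinatorial type, and it is uniformly good for $w_m$.

Fix a spanning tree of the underlying graph, and choose a lift $D_m$ of it in $\tilde\Delta_m$. Let $x_m$ be the image in $X$ of a vertex of $D_m$. The edges outside the spanning tree give a basis of $F_n$ whose members move $x_m$ by bounded amounts. By Lemma 4.1, after changing the lifts and passing to a subsequence, this basis is independent of $m$.

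Define $g_i$ by requiring that the $i$-th vertex on the axis of $w_m$ lie in $g_iD_m$. Then $d_G(g_i,g_{i+1})$ is bounded, and $g_ix_m$ is within bounded distance of the image of that vertex.

A reduced edge path with more edges than $\Delta_m$ has vertices contains an embedded circuit. Such a circuit represents a primitive element, so its length is at least $\eta$. Hence $|i-j|$ is bounded by a uniform linear function of the distance along the axis. By goodness, it is bounded by a uniform linear function of $d(g_ix_m,g_jx_m)$.

Lemma 2.5 now gives a stable subsequence of $(w_m)$. Thus $\rho$ is primitive-stable. ∎

## 5. Proof of Proposition C

Write the four-holed sphere as $P_1\cup_\alpha P_2$, where $P_1,P_2$ are pairs of pants. Let $\pi_1P_1=\langle a,b\rangle$, with $a,b$ peripheral and $\alpha=ab$.

Give $P_2$ a hyperbolic metric with two cusps and with geodesic boundary $\alpha$ of length $\eta$. Identify antipodal points of $\alpha$. This produces a complete non-orientable hyperbolic surface $N$, with a one-sided geodesic $u$ of length $\eta/2$, and
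$$\pi_1N=\langle u\rangle*_{u^2=\alpha}\pi_1P_2\subset\mathrm{Isom}(\mathbb H^2).$$
Let $\rho$ be the inclusion on $\pi_1P_2$, and put $\rho(a)=\rho(b)=u$. Then $B=\eta/2$ and $\ell(\alpha)=\eta$.

Any curve $\beta\ne\alpha$ is a union of essential simple arcs lying alternately in $P_1$ and $P_2$. An arc in $P_1$ represents an element of $\langle\alpha\rangle a^{\pm1}\langle\alpha\rangle$, so its image is an odd power of $u$. An arc in $P_2$ represents an element outside $\langle\alpha\rangle$. Thus $\rho(\beta)$ is cyclically reduced, of syllable length at least two, in the amalgam.

It follows that $\rho(\beta)$ is represented by a closed geodesic of $N$ that crosses $u$. This geodesic contains an arc in $P_2$ from $\alpha$ to itself. By the collar lemma,
$$\ell(\beta)\ge2\operatorname{arcsinh}\frac1{\sinh(\eta/2)}\ge2\log(1/\eta).$$

Finally, $\rho(\pi_1P_1)$ is abelian, so $\rho$ is invariant under the Dehn twist about $\alpha$. The infinitely many curves $T_\alpha^k\beta$ therefore have the same value of $\ell$. So $\rho$ fails the Bowditch condition and is not simple-stable. ∎
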